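\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{notation}[definition]{Notation}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ch}{char}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\tp{\mathsf{T}}
\def\eps{\varepsilon}

\title{The Rationality of the Fields of Invariants of the Alternating Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
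\maketitle

\begin{abstract}
We prove that Noether's problem has a positive answer for all alternating groups over all fields: the field $k(x_1,\ldots,x_n)^{A_n}$ is purely transcendental over $k$ for every $n$. We give explicit generators, built from the matrix with entries $1/(x_i-x_j)$. A variant of the argument treats the rotation subgroups of the Weyl groups of types $B_n$ and $D_n$ in characteristic different from $2$. As applications, we obtain generic polynomials for $A_n$ with $n-2$ parameters, solve the Grunwald problem for $A_n$, and show that the generic trace form of rank $n$ has essential dimension $\lfloor n/2\rfloor$.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the field of rational functions in $n$ variables that are invariant under even permutations.

Let $G\subseteq S_n$ act on $k(x_1,\ldots,x_n)$ by permuting the variables. Noether \cite{Noe17} asked whether the field of invariants is rational, that is, purely transcendental over $k$. When it is, the Galois extensions with group $G$ can be parametrized by free variables. The answer is negative for some cyclic groups over $\Q$ (\cite{Swa69,Len74}) and for some $p$-groups over $\mathbb{C}$ (\cite{Sal84}). For $G=S_n$ it is positive, by the theorem on symmetric functions.

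For the alternating group $A_n$ in characteristic different from $2$, the question is whether the variety
\[
w^2=\operatorname{disc}(T^n+a_1T^{n-1}+\cdots+a_n)
\]
is rational. Hilbert \cite{Hil92} showed that $A_n$ is a Galois group over $\Q$, but much less is known about Noether's problem. The answer is positive for $n\leq4$ (see \cite{Haj89}), and Maeda \cite{Mae89} proved that it is positive for $n=5$ over every field. Mestre \cite{Mes90} constructed a pencil through the general polynomial of odd degree along which the discriminant is constant modulo squares. Plans \cite{Pla09} used these pencils to reduce the case of odd $n$ over $\Q$ to that of $n-1$. As far as we know, the problem over $\Q$ has remained open for every $n\geq6$, and so has the existence of generic polynomials; see \cite{JLY02} for background.

We solve the problem for all $n$ and all fields. The main tool comes from integrable systems. It is the self-duality of the Calogero--Moser system \cite{Mos75,KKS78,Rui88,Wil98}, which we apply to the configurations whose momenta are all zero. This gives a new system of coordinates on the space of polynomials of degree $n$, in which the discriminant is one of the coordinates, up to a square. We prove everything that we need about this duality.

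\subsection{Main definitions}

Fix a field $k$ and an integer $n\geq2$. Write $n=2m+\eps$ with $\eps\in\{0,1\}$, and set $K=k(x_1,\ldots,x_n)$.

Let $e$ be the column vector $(1,\ldots,1)^{\tp}$. We consider the $n\times n$ matrices $X$ and $L$ given by
\[
X=\diag(x_1,\ldots,x_n),\qquad
L_{ij}=\begin{cases}\dfrac{1}{x_i-x_j}&\text{if } i\neq j,\\[1ex] 0&\text{if } i=j.\end{cases}
\]
Up to a scalar, $L$ is Moser's Lax matrix \cite{Mos75} with zero momenta. For odd $n$, its kernel also underlies Mestre's construction. Comparing entries gives
\begin{equation}\label{eq: rank one}
XL-LX=ee^{\tp}-I.
\end{equation}
Since $L$ is alternating, its principal minors of odd size vanish. Its characteristic polynomial therefore has the form
\[
\chi(t)=\det(tI-L)=t^n+q_1t^{n-2}+\cdots+q_mt^{\eps}.
\]

A permutation of the variables replaces $(X,L)$ by $(P^{\tp}XP,P^{\tp}LP)$, where $P$ is a permutation matrix of the same sign. Hence the $q_j$ lie in $K^{S_n}$, as do the coefficients of the characteristic polynomials of all the matrices $XL^j$.

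\subsection{Statements of the main results}

\begin{theorem}\label{thm: main}
For every field $k$ and every $n\geq2$, the field $k(x_1,\ldots,x_n)^{A_n}$ is rational over $k$.
\end{theorem}

This field has transcendence degree $n$, so it is enough to generate it by $n$ elements. The next two theorems do this.

\subsubsection{Generators in characteristic different from $2$}

\begin{notation}
Suppose that $\ch k\neq2$. We set $b_j=\tr(XL^{2j})$ for $0\leq j\leq n-m-1$, and
\[
\delta=\Pf(L)\quad\text{if $n$ is even},\qquad
\delta=\Pf\begin{pmatrix}L&e\\-e^{\tp}&0\end{pmatrix}\quad\text{if $n$ is odd}.
\]
\end{notation}

\begin{theorem}\label{thm: odd char}
Suppose that $\ch k\neq2$. Then $\delta^2=q_m$, and
\begin{align*}
K^{S_n}&=k(q_1,\ldots,q_{m-1},\,q_m,\,b_0,\ldots,b_{n-m-1}),\\
K^{A_n}&=k(q_1,\ldots,q_{m-1},\,\delta,\,b_0,\ldots,b_{n-m-1}).
\end{align*}
\end{theorem}

We prove this in \S\ref{subsec: odd char}.

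\subsubsection{Generators in characteristic $2$}

In characteristic $2$ the polynomial $\chi$ has multiple roots and Pfaffians are symmetric functions, so other generators are needed.

\begin{notation}
Suppose that $\ch k=2$. For $S\subseteq\{1,\ldots,n\}$, let $L_S$ be the corresponding principal submatrix of $L$. For a square matrix $M$, let $\sigma_2(M)$ be the sum of its principal $2\times2$ minors. For $1\leq j\leq m$ we set
\[
r_j=\sum_{|S|=2j}\Pf(L_S),\qquad \beta_j=\sigma_2(XL^{2j-1}).
\]
We also set
\[
s=\sum_{i<j}\frac{x_i}{x_i+x_j}.
\]
\end{notation}

\begin{theorem}\label{thm: char two}
Suppose that $\ch k=2$. Then $s^2+s=\beta_1$. If $n$ is even, we have
\begin{align*}
K^{S_n}&=k(r_1,\ldots,r_m,\,\beta_1,\,\beta_2,\ldots,\beta_m),\\
K^{A_n}&=k(r_1,\ldots,r_m,\,s,\,\beta_2,\ldots,\beta_m).
\end{align*}
If $n$ is odd, the same holds with $\tr X$ added to both lists.
\end{theorem}

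The element $\beta_1$ is Berlekamp's discriminant \cite{Ber76}. The theorem is proved in \S\ref{subsec: char two}.

\subsubsection{Weyl groups of types $B_n$ and $D_n$}

In \S\ref{sec: Weyl} we replace $L$ by its trigonometric analogue and obtain the following.

\begin{theorem}\label{thm: Weyl}
Suppose that $\ch k\neq2$ and $n\geq3$. Let $W$ be the group of signed permutations of $z_1,\ldots,z_n$, and let $H\subseteq W$ be a subgroup containing $[W,W]$. Then $k(z_1,\ldots,z_n)^H$ is rational over $k$. In particular, this holds for the subgroups of elements of determinant $1$ in the Weyl groups of types $B_n$ and $D_n$.
\end{theorem}

\subsubsection{Generic polynomials and trace forms}

We call an \'etale algebra $E$ of degree $n$ over a field $F$ \emph{even} if the absolute Galois group of $F$ acts on the $n$ geometric points of $E$ by even permutations. If $\ch F\neq2$, this means that the discriminant of $E$ is a square.

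\begin{theorem}\label{thm: generic}
For every field $k$ and every $n\geq3$, there is a monic separable polynomial $f\in k(t_1,\ldots,t_{n-2})[T]$ of degree $n$ such that:
\begin{itemize}
\item[(i)] the Galois group of $f$ is $A_n$;
\item[(ii)] every even \'etale algebra of degree $n$ over an infinite field $F\supseteq k$ is isomorphic to $F[T]/(f(a,T))$ for some $a\in F^{n-2}$ at which $f$ is defined.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor: Grunwald}
Let $n\geq3$, let $F$ be a number field and let $S$ be a finite set of places of $F$. For each $v\in S$, let $E_v$ be an even \'etale $F_v$-algebra of degree $n$. Then there is a field extension $E/F$ of degree $n$, whose Galois closure has group $A_n$, such that $E\otimes_FF_v\cong E_v$ for all $v\in S$.
\end{corollary}

The polynomial $\chi$ determines the whole trace form, and not only its discriminant. Trace forms have been classified over number fields in \cite{EK94}, and in rank at most $7$ over arbitrary fields of characteristic different from $2$ by Serre \cite{GMS03}. Recall that the essential dimension of a quadratic form over a field containing $k$ is the least transcendence degree over $k$ of an intermediate field to which the form descends.

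\begin{theorem}\label{thm: trace}
Suppose that $\ch k\neq2$.
\begin{itemize}
\item[(i)] Let $E$ be an \'etale algebra of degree $n$ over an infinite field $F\supseteq k$. There are an \'etale $F$-algebra $M$ of degree $m$ and a unit $u\in M$ such that $E$ and $M[\sqrt u]\times F^{\eps}$ have isometric trace forms.
\item[(ii)] The trace form of $K^{S_n}(x_1)/K^{S_n}$ has essential dimension $m$.
\end{itemize}
\end{theorem}

The lower bound in (ii) is a known consequence of Serre's work on Stiefel--Whitney invariants; what we add is the upper bound. These three statements are proved in \S\ref{sec: applications}.

\subsection*{Convention}
Throughout, $\Omega$ denotes an algebraically closed field containing $k$. For a subfield $F\subseteq\Omega$, we write $F^s$ for its separable closure in $\Omega$. The matrices and functions defined above can be evaluated at any $x\in\Omega^n$ with distinct entries, and we use the same symbols for their values.

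\section{Auxiliary computations}

\subsection{The invariants $\delta$ and $s$}

\begin{lemma}\label{lem: moments}
For every polynomial $g$ we have $e^{\tp}g(L)e=\tr g(L)$.
\end{lemma}

\begin{proof}
Multiply \eqref{eq: rank one} by $g(L)$ and take traces. The left-hand side gives zero, because $g(L)$ commutes with $L$.
\end{proof}

\begin{lemma}\label{lem: delta}
Suppose that $\ch k\neq2$. Then $\delta^2=q_m$, and $\pi(\delta)=\operatorname{sgn}(\pi)\delta$ for all $\pi\in S_n$.
\end{lemma}

\begin{proof}
The second assertion follows from the formula $\Pf(P^{\tp}AP)=\det(P)\Pf(A)$ and from the fact that permutation matrices fix $e$.

If $n$ is even, then $\delta^2=\det L=q_m$. If $n$ is odd, expanding the bordered determinant gives $\delta^2=e^{\tp}\adj(L)e$. The adjugate $\adj(L)$ is a polynomial in $L$, so Lemma~\ref{lem: moments} gives $\delta^2=\tr\adj(L)$. This is the sum of the principal minors of size $2m$, which is $q_m$.
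\end{proof}

\begin{lemma}\label{lem: s}
Suppose that $\ch k=2$. Then $s^2+s=\beta_1$ and $K^{A_n}=K^{S_n}(s)$. Moreover,
\[
\chi(t)=t^{\eps}R(t)^2,\qquad\text{where } R(t)=t^m+r_1t^{m-1}+\cdots+r_m\in K^{S_n}[t].
\]
\end{lemma}

\begin{proof}
The matrix $XL$ has zero diagonal, and its other entries are $x_i/(x_i+x_j)$. Hence
\[
\beta_1=\sum_{i<j}\frac{x_ix_j}{(x_i+x_j)^2}=s^2+s.
\]
The transposition $(i,i+1)$ adds $1$ to the term $x_i/(x_i+x_{i+1})$ of $s$ and permutes the other terms. So the stabilizer of $s$ in $S_n$ is $A_n$.

Finally, $q_j=\sum_{|S|=2j}\Pf(L_S)^2=r_j^2$. This gives the formula for $\chi$. It also shows that $r_j$ is symmetric, since square roots are unique in characteristic $2$.
\end{proof}

\subsection{Regular tuples}

\begin{definition}
A tuple $x\in\Omega^n$ with distinct entries is \emph{regular} if
\begin{itemize}
\item $\ch k\neq2$ and $\chi(t)$ has distinct roots, or
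\item $\ch k=2$, the polynomial $tR(t)$ has distinct roots, and every eigenspace of $L$ is a line.
\end{itemize}
\end{definition}

The condition on eigenspaces says that $I,L,\ldots,L^{n-1}$ are linearly independent. Thus regularity is a Zariski open condition on $L$, and it is not affected by multiplying $L$ by a nonzero scalar. In particular, it is preserved by the substitutions $x_i\mapsto\lambda(x_i-\mu)$ with $\lambda\neq0$.

\begin{lemma}\label{lem: regular}
The tuple of independent variables $(x_1,\ldots,x_n)$ is regular.
\end{lemma}

\begin{proof}
We let the points collide in pairs. Take a new variable $\eta$ and set $u_i=\eta/(x_{2i-1}-x_{2i})$ for $1\leq i\leq m$. Then $K(\eta)$ is the field of rational functions in $\eta$, the $u_i$, and the $x_j$ with $j$ odd. For the $\eta$-adic valuation in these variables, the entries of $\eta L$ are integral. Its reduction $\overline L$ is block diagonal, with blocks
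\[
\begin{pmatrix}0&u_i\\-u_i&0\end{pmatrix},\qquad 1\leq i\leq m,
\]
and with a further zero block of size $1$ if $n$ is odd. By openness, it suffices to check the conditions for $\overline L$.

If $\ch k\neq2$, the characteristic polynomial of $\overline L$ is $t^{\eps}\prod(t^2+u_i^2)$, which has distinct roots. If $\ch k=2$, the polynomial $tR(t)$ of $\overline L$ is $t\prod(t+u_i)$, which also has distinct roots. In this case different blocks have different eigenvalues and no $2\times2$ block is scalar, so every eigenspace is a line.
\end{proof}

\subsection{Descent}

\begin{lemma}\label{lem: descent}
Let $F\subseteq\Omega$ be a subfield.
\begin{itemize}
\item[(i)] Let $y_1,\ldots,y_l\in\Omega$ be the roots of a separable polynomial $h\in F[t]$ of degree $l$. Suppose that $p_1,\ldots,p_l\in\Omega$ satisfy $\sum_ip_iy_i^j\in F$ for $0\leq j<l$. Then there is a unique $p\in F[t]$ of degree less than $l$ with $p(y_i)=p_i$ for all $i$.
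\item[(ii)] Let $Z$ be a square matrix over $F^s$ such that $\gamma(Z)$ is conjugate to $Z$ for every $\gamma\in\Gal(F^s/F)$. Then $\det(TI-Z)\in F[T]$.
\end{itemize}
\end{lemma}

\begin{proof}
The trace form of $F[t]/(h)$ is nondegenerate. So there is $p\in F[t]$ of degree less than $l$ with $\sum_ip(y_i)y_i^j=\sum_ip_iy_i^j$ for $0\leq j<l$. Since the Vandermonde matrix of the $y_i$ is invertible, we get $p(y_i)=p_i$, and $p$ is unique. Part (ii) holds because the coefficients of $\det(TI-Z)$ are fixed by $\Gal(F^s/F)$.
\end{proof}

\section{Computation of $K^{S_n}$ and $K^{A_n}$}

\subsection{Strategy for the computation}

By Lemmas~\ref{lem: delta} and~\ref{lem: s}, the main task is to show that the listed symmetric functions generate all of $K^{S_n}$. That is, we must recover the characteristic polynomial of $X$ from them. We pass to a basis adapted to $L$. In this basis, Equation~\eqref{eq: rank one} determines $X$ away from the diagonal, and the listed functions determine the diagonal.

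\subsection{The case $\ch k\neq2$}\label{subsec: odd char}

The next lemma is the usual self-duality computation; compare \cite{KKS78,Wil98}.

\begin{lemma}\label{lem: dual basis}
Suppose that $\ch k\neq2$. Let $x\in\Omega^n$ be regular and let $y_1,\ldots,y_n$ be the roots of $\chi$. There is an invertible matrix $P$ with $P^{-1}LP=\diag(y_1,\ldots,y_n)$ and $P^{-1}e=e$, such that $Z=P^{-1}XP$ satisfies
\[
Z_{ij}=\frac{1}{y_j-y_i}\qquad\text{for } i\neq j.
\]
\end{lemma}

\begin{proof}
Choose any $P$ that diagonalizes $L$ as required, and set $v=P^{-1}e$ and $w=P^{\tp}e$. Conjugating \eqref{eq: rank one} by $P$ gives
\[
v_iw_i=1\quad\text{for all } i,\qquad (y_j-y_i)Z_{ij}=v_iw_j\quad\text{for } i\neq j.
\]
In particular, every $v_i$ is nonzero. After replacing $P$ by $P\diag(v_1,\ldots,v_n)$ we have $v=w=e$, and the formula follows.
\end{proof}

\begin{proposition}\label{prop: odd char}
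Suppose that $\ch k\neq2$ and let $x\in\Omega^n$ be regular. Let $F$ be the subfield generated over $k$ by $q_1,\ldots,q_m,b_0,\ldots,b_{n-m-1}$. Then $\prod_i(T-x_i)\in F[T]$.
\end{proposition}

\begin{proof}
Let $y_i$ and $Z$ be as in Lemma~\ref{lem: dual basis}. The $y_i$ are the roots of the separable polynomial $\chi\in F[t]$. For $0\leq j<n$ we have
\[
\sum_iZ_{ii}\,y_i^j=\tr(XL^j).
\]
If $j$ is even, this equals $b_{j/2}$. If $j$ is odd, then $L^j$ is skew-symmetric and has zero diagonal, so $\tr(XL^j)=0$. By Lemma~\ref{lem: descent}(i), there is $p\in F[t]$ with $Z_{ii}=p(y_i)$ for all $i$. Therefore
\begin{equation}\label{eq: Z}
Z_{ij}=\begin{cases}\dfrac{1}{y_j-y_i}&\text{if } i\neq j,\\[1ex] p(y_i)&\text{if } i=j.\end{cases}
\end{equation}
An element of $\Gal(F^s/F)$ permutes the $y_i$, and so it conjugates $Z$ by a permutation matrix. Lemma~\ref{lem: descent}(ii) shows that $\prod_i(T-x_i)=\det(TI-Z)$ lies in $F[T]$.
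\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: odd char}]
The field $k(q_1,\ldots,q_m,b_0,\ldots,b_{n-m-1})$ is contained in $K^{S_n}$. By Lemma~\ref{lem: regular} and Proposition~\ref{prop: odd char}, it contains the elementary symmetric functions. Hence it equals $K^{S_n}$.

Its $n$ generators are then algebraically independent, and in particular $q_m\neq0$. By Lemma~\ref{lem: delta}, we have $\delta\neq0$ and $K^{A_n}=K^{S_n}(\delta)$. Since $q_m=\delta^2$, the generator $q_m$ can be dropped.
\end{proof}

\begin{remark}
Formula~\eqref{eq: Z} gives the parametrization explicitly. For example, let $n=3$. The roots of $\chi$ are $y,-y,0$ with $y^2=-q_1$. After a translation of $T$, the diagonal of $Z$ is $(0,0,c)$. Setting $w=1/(4q_1)$, we find
\[
\det(TI-Z)=T^3-cT^2-9wT+cw.
\]
The discriminant of this cubic is $4w(c^2+27w)^2$, which is $q_1$ times a square.
\end{remark}

\subsection{The case $\ch k=2$}\label{subsec: char two}

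Now $L$ is not diagonalizable, and we use a block form instead. Let $x\in\Omega^n$ be regular and let $y_1,\ldots,y_m$ be the roots of $R$. They are distinct and nonzero. We divide matrices into blocks indexed by $1,\ldots,m$, each index accounting for two rows and two columns. If $n$ is odd, there is a further index $0$, which accounts for one row and one column, and we set $y_0=0$. We write $N_{ij}$ for the block in position $(i,j)$ of $ee^{\tp}$, all of whose entries are $1$, and we set $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{lem: block basis}
Suppose that $\ch k=2$ and let $x\in\Omega^n$ be regular. The pair $(X,L)$ is simultaneously conjugate to a pair $(Z,Y)$ with the following blocks:
\begin{itemize}
\item[(a)] $Y$ is block diagonal, with blocks $Y_i=y_iJ$ for $i\geq1$, and $Y_0=0$;
\item[(b)] $Z_{ii}=\diag(a_i,a_i')$ with $a_i+a_i'=1/y_i$, for $i\geq1$;
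\item[(c)] $Z_{ij}=N_{ij}/(y_i+y_j)$ for $i\neq j$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the bilinear form $B(v,w)=v^{\tp}w$ on $\Omega^n$. Both $X$ and $L$ are self-adjoint, and for every $v$ we have
\[
B(v,Lv)=0,\qquad B(v,v)=B(e,v)^2.
\]
Let $V_i$ be the generalized eigenspace of $L$ for $y_i$. By Lemma~\ref{lem: s}, it is a plane for $i\geq1$ and a line for $i=0$. These spaces are mutually orthogonal, so $B$ is nondegenerate on each of them.

Let $i\geq1$. Suppose that $B$ were alternating on $V_i$. Then the alternating form $B(v,Lw)$ on this plane would be a multiple of $B$, so $L$ would be scalar on $V_i$. This contradicts regularity. Hence $V_i$ contains a vector $v$ with $B(v,v)=1$. Its orthogonal complement in $V_i$ is a nondegenerate line, so $V_i$ has an orthonormal basis. The line $V_0$ has one as well.

Choose any orthonormal bases of the $V_i$, and let $Z$ and $Y$ be the matrices of $X$ and $L$ in the resulting basis of $\Omega^n$. Then $Z$ is symmetric, and $Y$ is alternating and block diagonal. Since the block $Y_i$ has eigenvalue $y_i$, we get (a). Each basis vector $v$ satisfies $B(e,v)^2=1$, so all the coordinates of $e$ are again $1$. Thus Equation~\eqref{eq: rank one} becomes
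\begin{equation}\label{eq: blocks}
ZY+YZ=ee^{\tp}+I.
\end{equation}

For $i\geq1$, the symmetry of $Z_{ii}$ gives $Z_{ii}J+JZ_{ii}=\tr(Z_{ii})J$. The block $(i,i)$ of \eqref{eq: blocks} therefore reads $y_i\tr(Z_{ii})J=J$, so that $\tr(Z_{ii})=1/y_i$. In characteristic $2$, a $2\times2$ matrix with nonzero trace has distinct eigenvalues. The two eigenlines of the symmetric matrix $Z_{ii}$ are then orthogonal, and hence nondegenerate. So we may choose the orthonormal basis of $V_i$ to consist of eigenvectors of $Z_{ii}$. This gives (b).

For $i\neq j$, the block $(i,j)$ of \eqref{eq: blocks} reads $Z_{ij}Y_j+Y_iZ_{ij}=N_{ij}$. This linear equation for $Z_{ij}$ has a unique solution, because $Y_i$ and $Y_j$ have no common eigenvalue. Since $N_{ij}Y_j+Y_iN_{ij}=(y_i+y_j)N_{ij}$, we get (c).
\end{proof}

\begin{proposition}\label{prop: char two}
Suppose that $\ch k=2$ and let $x\in\Omega^n$ be regular. Let $F$ be the subfield generated over $k$ by $r_1,\ldots,r_m,\beta_1,\ldots,\beta_m$, together with $\tr X$ if $n$ is odd. Then $\prod_i(T-x_i)\in F[T]$.
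\end{proposition}

\begin{proof}
We compute $\beta_l$ using Lemma~\ref{lem: block basis}. Set $M=ZY^{2l-1}$. Its blocks are $M_{00}=0$ and
\[
M_{ii}=y_i^{2l-1}\begin{pmatrix}0&a_i\\a_i'&0\end{pmatrix}\quad(i\geq1),\qquad
M_{ij}=\frac{y_j^{2l-1}}{y_i+y_j}N_{ij}\quad(i\neq j).
\]
All diagonal entries of $M$ vanish. So $\sigma_2(M)$ is the sum, over the positions above the diagonal, of the product of the entry in that position and the entry in the transposed position. Each pair of distinct block indices contributes two or four equal terms, and these cancel. Hence
\[
\beta_l=\sum_{i=1}^m y_i^{4l-2}a_ia_i'=\sum_{i=1}^m\big(y_i^2a_ia_i'\big)\big(y_i^4\big)^{l-1},\qquad 1\leq l\leq m.
\]

The $y_i^4$ are distinct, and they are the roots of $t^m+r_1^4t^{m-1}+\cdots+r_m^4\in F[t]$. By Lemma~\ref{lem: descent}(i), there is $p\in F[t]$ with $y_i^2a_ia_i'=p(y_i^4)$ for all $i\geq1$. So $a_i$ and $a_i'$ are the two roots of the separable polynomial
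\[
y_i^2T^2+y_iT+p(y_i^4).
\]
If $n$ is odd, we also have $Z_{00}=\tr X+\sum_{i\geq1}1/y_i\in F$.

It follows that $Z$ has entries in $F^s$. An element $\gamma\in\Gal(F^s/F)$ permutes $y_1,\ldots,y_m$, and if $\gamma(y_i)=y_j$, then $\gamma$ maps $\{a_i,a_i'\}$ to $\{a_j,a_j'\}$. By (b) and (c), it conjugates $Z$ by a permutation matrix. Lemma~\ref{lem: descent}(ii) now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: char two}]
The elements listed for $K^{S_n}$ are symmetric. By Lemma~\ref{lem: regular} and Proposition~\ref{prop: char two}, the field that they generate contains the elementary symmetric functions, so it is $K^{S_n}$. By Lemma~\ref{lem: s}, we have $K^{A_n}=K^{S_n}(s)$, and the generator $\beta_1=s^2+s$ can be dropped.
\end{proof}

\subsection{Conclusion of the computation}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
By Theorems~\ref{thm: odd char} and~\ref{thm: char two}, the field $K^{A_n}$ is generated over $k$ by $n$ elements. It has transcendence degree $n$, so these elements are algebraically independent.
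\end{proof}

\section{Computation of the invariants in types $B_n$ and $D_n$}\label{sec: Weyl}

In this section $\ch k\neq2$ and $n\geq3$. We embed $K$ in $K'=k(z_1,\ldots,z_n)$ by setting $x_i=z_i^2$, so that $(K')^W=K^{S_n}$. Recall that $W/[W,W]\cong(\Z/2\Z)^2$. Its three nontrivial characters are the sign of the underlying permutation, the character by which $W$ acts on $z_1\cdots z_n$, and the determinant.

The case of even $n$ rests on the following result. Its proof uses the trigonometric form of the duality, due to Ruijsenaars \cite{Rui88}.

\begin{proposition}\label{prop: trigonometric}
Suppose that $n=2m\geq4$. Then $K^{S_n}$ is generated over $k$ by $n$ elements, two of which, say $A$ and $A'$, satisfy
\[
(K')^{[W,W]}=K^{S_n}\big(\sqrt A,\sqrt{A'}\big).
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the alternating matrix with $\Lambda_{ij}=2z_iz_j/(x_i-x_j)$ for $i\neq j$. With $z=(z_1,\ldots,z_n)^{\tp}$, we have
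\begin{equation}\label{eq: trig}
X\Lambda-\Lambda X+2X=2zz^{\tp}.
\end{equation}
An element of $W$ conjugates the pair $(X,\Lambda)$ by a signed permutation matrix of the same determinant. Hence the traces $\tr(X\Lambda^j)$ lie in $K^{S_n}$, and so do the coefficients of the even polynomial $\psi(t)=\det(tI-\Lambda)$. Moreover, $W$ acts on $\Pf(\Lambda)$ by the determinant.

Let $y_1,\ldots,y_n$ be the roots of $\psi$. As in Lemma~\ref{lem: regular}, set $u_i=\eta/(z_{2i-1}-z_{2i})$. Then $\eta\Lambda$ is $\eta$-adically integral, and its reduction has characteristic polynomial $\prod_i(t^2+z_{2i-1}^2u_i^2)$, which is separable. Thus $\eta(y_i-y_j)$ is a unit for $i\neq j$, for any extension of the valuation. In particular, the $y_i$ are distinct and $y_j-y_i+2\neq0$ for all $i,j$.

Let $Z$ be the matrix of $X$ in an eigenbasis of $\Lambda$. By Lemma~\ref{lem: descent}(i), there is $p\in K^{S_n}[t]$ of degree less than $n$ with $Z_{ii}=p(y_i)$. We have $\sum_ip(y_i)y_i^j=\tr(X\Lambda^j)=0$ for odd $j$, and the set of roots is stable under $y\mapsto-y$. So these sums do not change, for any $j$, when $p(t)$ is replaced by $p(-t)$. Therefore $p$ is even.

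Equation~\eqref{eq: trig} gives $(y_j-y_i+2)Z_{ij}=2v_iw_j$ for some vectors $v,w$. In particular $v_iw_i=p(y_i)$, and
\[
Z=\diag(v_i)\,C\,\diag(w_i),\qquad\text{where } C_{ij}=\frac{2}{y_j-y_i+2}.
\]
So $X$ has the same characteristic polynomial as $\diag(p(y_i))\,C$. We apply Lemma~\ref{lem: descent}(ii) to this matrix, over the field generated by $k$ and the coefficients of $\psi$ and $p$. It shows that $K^{S_n}$ is generated by the coefficients of $1,t^2,\ldots,t^{n-2}$ in $\psi$ and in $p$. These are $n$ elements. Since $m\geq2$, an affine change of these generators makes $A=\psi(0)$ and $A'=\psi(1)$ two of them.

By Cauchy's determinant formula,
\[
(z_1\cdots z_n)^2=\det X=\prod_ip(y_i)\cdot\prod_{i\neq j}\frac{y_j-y_i}{y_j-y_i+2}.
\]
Write the roots of $\psi$ as $\pm\alpha_1,\ldots,\pm\alpha_m$. The first product is the square of $\prod_ip(\alpha_i)\in K^{S_n}$. Among the differences $y_j-y_i$, each expression $\pm\alpha_a\pm\alpha_b$ with $a<b$ occurs twice. The corresponding factors give the square of a function that is invariant under signed permutations of the $\alpha_a$, and this function lies in $K^{S_n}$. The remaining differences are the $\pm2\alpha_a$. They contribute
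\[
\prod_a\frac{-\alpha_a^2}{1-\alpha_a^2}=\frac{\psi(0)}{\psi(1)}.
\]
Thus $(z_1\cdots z_n)^2$ is $AA'$ times a square in $K^{S_n}$, while $\Pf(\Lambda)^2=A\neq0$. The group $W$ acts on $z_1\cdots z_n$ and on $\Pf(\Lambda)$ by distinct nontrivial characters. So these two elements generate $(K')^{[W,W]}$ over $K^{S_n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Weyl}]
Suppose that $n$ is even. By Proposition~\ref{prop: trigonometric}, the field $(K')^H$ is $K^{S_n}$, or it is obtained from $K^{S_n}$ by adjoining $\sqrt A$, or $\sqrt{A'}$, or $\sqrt{AA'}$, or both $\sqrt A$ and $\sqrt{A'}$. Each of these fields is generated by $n$ elements.

Suppose that $n$ is odd. Let $\Delta=\prod_{i<j}(x_i-x_j)^2$. Then $(K')^H$ is either $F$ or $F(\sqrt g)$, where $F$ is $K^{S_n}$ or $K^{A_n}$, and $g$ is $x_1\cdots x_n$ or $x_1\cdots x_n\Delta$. In both cases $g$ is homogeneous of odd degree $d$ in the $x_i$. The generators of $F$ in Theorem~\ref{thm: odd char} are homogeneous, and $b_0$ has degree $1$. Dividing the others by powers of $b_0$, we get $F=F_0(b_0)$, where $F_0$ is rational and is the subfield of elements of degree $0$. Then $g=g_0b_0^d$ with $g_0\in F_0$, and $F(\sqrt g)=F_0(\sqrt{g_0b_0})$ is rational.
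\end{proof}

\section{Application: Generic polynomials and trace forms}\label{sec: applications}

Let $E$ be an \'etale algebra of degree $n$ over an infinite field $F\supseteq k$, and let $\varphi_1,\ldots,\varphi_n\colon E\to F^s$ be its geometric points. We identify $E\otimes_FF^s$ with $(F^s)^n$, so that $\theta\in E$ corresponds to the tuple $x(\theta)=(\varphi_i(\theta))_i$. Since $F$ is infinite, these tuples are Zariski dense.

\subsection{Generic polynomials for $A_n$}

The passage from rational invariants to generic polynomials and to the Grunwald problem is standard \cite{Sal82,KM00}. We give the argument in order to count the parameters.

\begin{proof}[Proof of Theorem~\ref{thm: generic}]
Define $\lambda,\mu\in K^{A_n}$ by
\[
\mu=\frac{b_1}{\tr(L^2)},\quad\lambda=\frac1{b_0-n\mu}\quad\text{if }\ch k\neq2,\qquad
\mu=\frac{s}{r_1},\quad\lambda=r_1\quad\text{if }\ch k=2.
\]
Here $\tr(L^2)=-2q_1$, and the denominators are nonzero by the algebraic independence of our generators. The tuple $\widetilde x_i=\lambda(x_i-\mu)$ is regular, and its matrices are $\lambda(X-\mu I)$ and $\lambda^{-1}L$.

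Evaluate the $n$ generators of $K^{A_n}$ at $\widetilde x$. If $\ch k\neq2$, we get $b_0(\widetilde x)=1$ and $b_1(\widetilde x)=0$. If $\ch k=2$, we get $r_1(\widetilde x)=1$ and $s(\widetilde x)=s+\mu r_1=0$. Let $t_1,\ldots,t_{n-2}\in K^{A_n}$ be the other values, and set $F_0=k(t_1,\ldots,t_{n-2})$. By Propositions~\ref{prop: odd char} and~\ref{prop: char two},
\begin{equation}\label{eq: generic}
f=\prod_i\big(T-\lambda(x_i-\mu)\big)\in F_0[T].
\end{equation}

Hence $F_0(\lambda,\mu)$ contains $K^{S_n}$. It also contains $\delta=\lambda^m\delta(\widetilde x)$ if $\ch k\neq2$, and $s=\lambda\mu$ if $\ch k=2$. So it equals $K^{A_n}$, and $t_1,\ldots,t_{n-2},\lambda,\mu$ are algebraically independent. The Galois group of $f$ over $F_0$ is therefore the same as over $K^{A_n}$. This proves (i).

Now let $E$ be even. Choose $\theta\in E$ such that $x(\theta)$ has distinct entries, the functions $t_j,\lambda^{\pm1},\mu$ are defined at $x(\theta)$, and $f$ is defined at $a=(t_j(x(\theta)))_j$. The group $\Gal(F^s/F)$ acts on $x(\theta)$ by even permutations, so the values of $t_j$, $\lambda$ and $\mu$ lie in $F$. By \eqref{eq: generic}, $f(a,T)$ is the characteristic polynomial of the image of $\theta$ under an invertible affine map over $F$. This element generates $E$, which proves (ii).
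\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: Grunwald}]
Apply Theorem~\ref{thm: generic} with $k=F$, and choose $a_v\in F_v^{n-2}$ with $E_v\cong F_v[T]/(f(a_v,T))$. The isomorphism class of this algebra is constant near $a_v$, by Krasner's lemma at the finite places and by continuity of roots at the infinite ones. By Hilbert's irreducibility theorem with weak approximation \cite{Eke90}, the points $a\in F^{n-2}$ at which $f$ keeps its Galois group are dense in $\prod_{v\in S}F_v^{n-2}$. Take such an $a$ close to every $a_v$, and set $E=F[T]/(f(a,T))$.
\end{proof}

\subsection{Trace forms}

\begin{proof}[Proof of Theorem~\ref{thm: trace}]
By Lemma~\ref{lem: regular}, there is $\theta\in E$ such that $x(\theta)$ is regular. The corresponding matrix $L$ commutes with the action of $\Gal(F^s/F)$ on $E\otimes_FF^s$, so it defines an $F$-linear endomorphism of $E$. The vector $e$ is the unit of $E$, and the trace form is the restriction of $v^{\tp}w$.

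By Lemma~\ref{lem: dual basis}, $e$ is a cyclic vector for $L$. So $g\mapsto g(L)e$ is an isomorphism of vector spaces from $D=F[t]/(\chi)$ to $E$. Since $L^{\tp}=-L$, Lemma~\ref{lem: moments} gives
\begin{equation}\label{eq: trace form}
\Tr_{E/F}\big((g(L)e)^2\big)=e^{\tp}g(-L)g(L)e=\Tr_{D/F}\big(g(-t)g(t)\big).
\end{equation}
Write $\chi(t)=t^{\eps}Q(-t^2)$ and set $M=F[u]/(Q(u))$. As $\chi$ is separable, $M$ is \'etale of degree $m$, the element $u$ is a unit, and $D\cong M[t]/(t^2+u)\times F^{\eps}$. On an element $a+bt$ of the first factor, the form \eqref{eq: trace form} takes the value $2\Tr_{M/F}(a^2+ub^2)$. This is the trace form of $M[\sqrt u]$. The second factor is orthogonal to the first and carries its own trace form. This proves (i).

For (ii), take $F=K^{S_n}$ and $\theta=x_1$. By \eqref{eq: trace form}, the trace form descends to $k(q_1,\ldots,q_m)$, so its essential dimension is at most $m$.

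For the opposite inequality we may assume that $k$ is algebraically closed. Suppose that the form descends to a field of transcendence degree less than $m$. Such a field has cohomological dimension less than $m$, so the Stiefel--Whitney class $w_m$ of the form vanishes. The extension $K/K^{S_n}$ is a versal $S_n$-torsor, and a cohomological invariant that vanishes on a versal torsor is zero \cite[Part I, Theorem 12.3]{GMS03}. Hence $w_m$ vanishes on every trace form of rank $n$ over every field containing $k$. But over the rational function field $F'=k(u_1,\ldots,u_m)$, the trace form of $\prod_iF'(\sqrt{u_i})\times(F')^{\eps}$ has $w_m=(u_1)\cdots(u_m)\neq0$. This is a contradiction.
\end{proof}

\end{document}
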